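\documentclass[11pt, reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb, amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newcommand{\pl}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\hD}{\widehat D}
\newcommand{\ep}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\fe}{\mathfrak e}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\dv}{div}

\title[Positive energy with respect to static spacetimes]{Positive energy with respect to static spacetimes near anti-de Sitter}
\author{Claude}
\date{Autonomous unpublished manuscript}
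\begin{document}

\begin{abstract}
We prove a positive energy theorem with respect to every complete static vacuum $3+1$ spacetime that is sufficiently close to anti-de Sitter. These references form an infinite-dimensional family and, in general, have no Killing spinors and no spatial symmetry. The physical slice is any complete manifold with scalar curvature at least $-6$ that is asymptotic to the reference. It need not be close to the reference in the interior, and it may have any topology and contain black holes. We deduce that the quasi-local energy of Chen, Wang, Wang and Yau with respect to these references is nonnegative for maximal data and for convex surfaces of any size in the static slice on which the static potential increases outward. It vanishes only for regions of the reference.
\end{abstract}
\maketitle

\section{Introduction}
Gravitational energy is measured against a reference spacetime, and a positive energy theorem identifies the reference as a ground state. Such theorems are known for the Minkowski spacetime \cite{SY,Witten}, the anti-de Sitter spacetime \cite{Wang,CH} and the Horowitz--Myers soliton \cite{BH}. Quasi-local versions are known for Minkowski and hyperbolic references \cite{ST02,WY09,WY07,ST07}, for the Schwarzschild reference in the presence of a horizon \cite{LM}, and, as a rigidity theorem, for small spherical caps \cite{ZZ}. All of these references are highly symmetric. Chen, Wang, Wang and Yau \cite{CWWY} defined a quasi-local energy with respect to an arbitrary static spacetime. They did not expect a simple positivity property, and proved a second variation inequality for a surface in the reference under an infinitesimal rigidity assumption. For static references without symmetry, the positivity results we know of concern metrics close to the reference: see Qing--Yuan \cite{QY} for small balls and An--Huang \cite{AH} for asymptotically flat exteriors. In this paper we prove positivity, with no closeness assumption on the physical data, for an infinite-dimensional family of complete references.

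The family arises when the cosmological constant is negative. By Graham--Lee \cite{GL} and Anderson--Chru\'sciel--Delay \cite{ACD}, each metric $\gamma$ on $S^2$ near the round one gives a complete static vacuum spacetime with conformal infinity $-dt^2+\gamma$. It is the natural candidate for the ground state with that boundary condition, and its holographic energy is known to be nonpositive \cite{HW}. Spinorial lower bounds for energies with such boundary conditions appear in \cite{CS,CW}. However, equality in Witten's linear argument requires a Killing spinor, so that argument does not identify these spacetimes as minimizers.

Throughout, $\Lambda=-3$. A metric $-V^2dt^2+g_0$ on $\mathbb R\times M_0$, with $\dim M_0=3$, solves the vacuum Einstein equation if and only if
\begin{equation}\label{static}
\na^2V=V(g_0+W),\qquad \tr W=0,\qquad\text{where } W=Ric_{g_0}+2g_0 .
\end{equation}
The tensor $W$ is the electric part of the Weyl curvature.

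\begin{definition}\label{near}
A static vacuum spacetime $\mathfrak S=(\mathbb R\times M_0,-V^2dt^2+g_0)$ is $\ep$-nearly anti-de Sitter if $(M_0,g_0)$ is connected and complete without boundary, $V$ attains the minimum value $1$ at a point $o$, and
\begin{equation}\label{small}
|W|+|\na W|\le \ep V^{-11/4}.
\end{equation}
\end{definition}

We fix such a reference $\mathfrak S$ and assume that $\ep\le\ep_0$, where $\ep_0>0$ is a sufficiently small universal constant. In particular, $\ep_0$ does not depend on the physical data.

The paper is organized as follows. In \S 2 we check that the spacetimes of \cite{ACD} near anti-de Sitter satisfy Definition \ref{near}, and we define the energy. In \S 3 we show that two independent spinors on any oriented Riemannian $3$-manifold determine a map into $M_0$, and we derive a Witten-type formula for this map (Proposition \ref{formula}). The main result is Theorem \ref{main}: every complete $3$-manifold with $R\ge-6$ that is asymptotic to $\mathfrak S$ has nonnegative energy with respect to $\mathfrak S$, and only $M_0$ has zero energy. Positivity and rigidity of the quasi-local energy of \cite{CWWY} follow in Theorem \ref{quasilocal}. The condition $R\ge -6$ covers time-symmetric and maximal initial data with nonnegative energy density. We do not treat non-maximal data or isometric embeddings that leave the static slice.

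\section{Energy with respect to a nearly anti-de Sitter reference}
In this section we collect the properties of the reference and define the two energies. We write $a\simeq b$ if $a/b$ lies between two positive universal constants.

\subsection{Geometry of the reference spacetime}
Let $S_t=\{V=t\}\subset M_0$ and $Y=\na V/V$. By \eqref{static},
\begin{equation}\label{Y}
\na Y=g_0+W-Y\otimes Y,\qquad Y(\log V)=|Y|^2 .
\end{equation}

\begin{lem}\label{geometry}
The function $V$ is proper, $M_0$ is diffeomorphic to $\mathbb R^3$, the surfaces $S_t$ with $t>1$ are strictly convex spheres, and every backward flow line of $Y$ converges to $o$. Moreover,
\begin{equation}\label{kappa}
\big|V^2-|\na V|^2-1\big|\le 3\ep
\end{equation}
and $|S_t|\simeq t^2$ for $t\ge2$. In particular, $|Y|<1$, and $V^{-p}$ is integrable if and only if $p>2$.
\end{lem}
\begin{proof}
The first sentence follows from $\na^2V\ge\frac12g_0$. The function $\kappa=V^2-|\na V|^2$ satisfies $\kappa(o)=1$ and
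\[ |Y(\kappa)|=2|W(\na V,\na V)|\le2\ep V^{-7/4}\,Y(V). \]
Integration along the flow lines gives \eqref{kappa}. Since $\Delta V=3V$, the function $f(t)=\int_{S_t}|\na V|$ satisfies
\[ f'(t)=3t\int_{S_t}|\na V|^{-1}=\big(3t^{-1}+O(t^{-3})\big)f(t). \]
Hence $f\simeq t^3$ and $|S_t|\simeq t^2$. By the coarea formula, $\int_{\{V\ge2\}} V^{-p}\simeq\int_2^\infty t^{1-p}dt$.
\end{proof}

The next proposition only supplies examples, and is not used in the later proofs.

\begin{prop}\label{examples}
For every $\ep>0$ and every smooth metric $\gamma$ on $S^2$ that is sufficiently $C^3$-close to the unit round metric, there is an $\ep$-nearly anti-de Sitter spacetime whose conformal infinity is $-dt^2+\gamma$, up to a constant rescaling of $t$.
\end{prop}
\begin{proof}
Consider the hyperbolic metric $\cosh^2r\,d\vartheta^2+g_{\mathbb H^3}$ on $S^1\times B^3$, and let $\rho$ be a defining function of the boundary. The perturbation theorem of \cite{GL}, in the form given by \cite[Theorem A]{Lee} and its proof, yields an Einstein metric $\mathbf g$ with conformal infinity $d\vartheta^2+\gamma$. As $\gamma$ tends to the round metric, $\rho^2\mathbf g$ tends to the compactified hyperbolic metric in $C^{2,3/4}$ up to the boundary. The construction commutes with rotations and reflections of $S^1$, so $\mathbf g=V^2d\vartheta^2+g_0$, and $(g_0,V)$ solves \eqref{static}; see \cite{ACD}.

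The Weyl tensor of $\rho^2\mathbf g$ tends to zero in $C^{0,3/4}$. It also vanishes on the boundary: by \cite{CDLS}, $\mathbf g$ has a smooth Fefferman--Graham expansion, so its Weyl tensor $\mathbf W$ satisfies $|\mathbf W|_{\mathbf g}=O(\rho^3)$. Therefore $\sup\rho^{-11/4}|\mathbf W|_{\mathbf g}\to0$. Interior estimates on unit balls for the equation $\Delta\mathbf W=-6\mathbf W+\mathbf W*\mathbf W$ give the same conclusion for $\na\mathbf W$. Now $W$ is a component of $\mathbf W$, the slices $\vartheta=\text{const}$ are totally geodesic, and $V$ is comparable to $\rho^{-1}$. Dividing $V$ by its minimum, we obtain \eqref{small}.
\end{proof}

If $\gamma$ does not have constant curvature, then $-dt^2+\gamma$ is not conformally flat, and the spacetime is not anti-de Sitter.

\subsection{Definition of the energy}
The mean curvature of a surface with respect to a unit normal $\nu$ is $H=\dv\nu$. A metric has a \emph{corner} along a closed two-sided surface $\Sigma$ if it is continuous and is smooth up to $\Sigma$ from each side. In that case $H_-$ and $H_+$ denote the mean curvatures on the two sides, both taken with respect to the normal pointing from the $-$ side to the $+$ side.

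\begin{definition}\label{asymptotic}
Let $(M,g)$ be a connected complete Riemannian $3$-manifold, possibly with a corner and with compact boundary. It is asymptotic to $\mathfrak S$ if one of its ends is identified with $\{V\ge t_0\}\subset M_0$ in such a way that $h=g-g_0$ satisfies
\[ |h|+|\na h|=O(V^{-q})\quad\text{for some }q>\tfrac32 . \]
No condition is placed on the other ends. The total energy with respect to $\mathfrak S$ is
\begin{equation}\label{energy}
\cE=\frac1{16\pi}\lim_{t\to\infty}\int_{S_t}\mathbb U(\nu),\qquad
\mathbb U=V(\dv h-d\tr h)+(\tr h)\,dV-h(\na V,\cdot),
\end{equation}
where all operations refer to $g_0$.
\end{definition}

This is the usual Hamiltonian associated with $\pl/\pl t$; see \cite{CH}. We say that $(M,g)$ satisfies the \emph{energy condition} if $R\ge-6$, if $H_-\ge H_+$ along the corner, and if $H\ge0$ on $\pl M$ with respect to the normal pointing out of $M$. A minimal boundary is thus allowed. Under this condition the limit \eqref{energy} exists in $(-\infty,\infty]$, by Lemma \ref{flux}.

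Next, let $\Sigma$ be a closed surface in a physical spacetime with spacelike mean curvature vector $\vec H$. Let $X$ be an isometric embedding of $\Sigma$ into $M_0$ with mean curvature $H_0$. The quasi-local energy of \cite{CWWY} is then
\begin{equation}\label{qle}
E\Big(\Sigma,X,\frac{\pl}{\pl t}\Big)=\frac1{8\pi}\int_\Sigma V\big(H_0-|\vec H|\big)\,d\Sigma .
\end{equation}

\section{A Witten-type formula for static manifolds}
In this section we extend the identity of Witten and Nester \cite{Witten,Nester}, in its hyperbolic form \cite{AD,Wang,CH}, to the reference $\mathfrak S$. The constants $C$ in this section are universal.

Let $\sigma_a$ be the Pauli matrices, so that $\sigma_a\sigma_b=\delta_{ab}+i\epsilon_{abc}\sigma_c$, and write $\sigma(v)=v^a\sigma_a$. Matrices carry the Hilbert--Schmidt norm, and $s(\Psi)$ is the smallest singular value of a $2\times2$ matrix $\Psi$.

An oriented Riemannian $3$-manifold has a spinor bundle $\mathbb S$ of rank two. In a local spin frame, let $e^a$ be the coframe, let $*e^a=\frac12\epsilon_{abc}e^b\wedge e^c$, and write the Levi-Civita connection as $\na v=dv+\omega\times v$. The Killing connection $\hn_Z=\na_Z-\frac12\sigma(Z)$ on $\mathbb S$ has the connection form
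\[ \theta=-\tfrac i2\sigma(\omega)-\tfrac12\fe,\qquad \fe=\sigma(e). \]
The structure equations read $de+\omega\times e=0$ and $(d\omega+\frac12\omega\times\omega)^a=G_{ab}*e^b$, where $G=Ric-\frac R2g$. Since $\fe\wedge\fe=2i\sigma(*e)$, they give
\begin{align}
\label{torsion} d\fe-\theta^\dagger\wedge\fe+\fe\wedge\theta&=0,\\
\label{curvature} \Theta:=d\theta+\theta\wedge\theta&=-\tfrac i2\,\sigma_a(G_{ab}-\delta_{ab})*e^b .
\end{align}
We use the subscript $0$ for these objects on $M_0$, where $G-g_0=W$.

\subsection{Spinors adapted to the static potential}
On $M_0$ consider the Hermitian endomorphism $\cT_0=V+\sigma(\na V)$ of $\mathbb S$. By \eqref{kappa}, its eigenvalues satisfy $V\pm|\na V|\simeq V^{\pm1}$. The static equation \eqref{static} gives
\begin{equation}\label{dT}
d\cT_0+\theta_0\cT_0+\cT_0\theta_0^\dagger=\na\cT_0-\tfrac12(\fe_0\cT_0+\cT_0\fe_0)=V\sigma_aW_{ab}\,e_0^b=:\mathcal S .
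\end{equation}

\begin{lem}\label{spinor}
There is a smooth section $\Psi_0$ of $\mathrm{Hom}(\mathbb C^2,\mathbb S)$ over $M_0$ such that $\Psi_0(o)$ is a spin frame, $\Psi_0\Psi_0^\dagger=\cT_0$, and
\begin{equation}\label{almost}
|\hn\Psi_0|+|\na\hn\Psi_0|\le C\ep V^{-1/2}.
\end{equation}
\end{lem}
\begin{proof}
By \eqref{dT}, the connection $\na'=\hn-\frac12\mathcal S\cT_0^{-1}$ preserves $\cT_0$, regarded as a section of $\mathbb S\otimes\overline{\mathbb S}$. Choose a spin frame at $o$ and extend it by $\na'$-parallel transport along the flow lines of $Y$. Since $\na Y(o)>0$, the backward flow converges to $o$ exponentially, together with all its derivatives, on compact sets. The resulting section $\Psi_0$ is therefore smooth. As $\cT_0(o)=I$, we have $\Psi_0\Psi_0^\dagger=\cT_0$, and so
\[ |\Psi_0|\simeq|\Psi_0^{-1}|\simeq V^{1/2}. \]
Write $\na'\Psi_0=\Psi_0b$. Then $b$ is a one-form with values in the skew-Hermitian matrices, $b(Y)=0$, and
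\begin{equation}\label{b}
\hn\Psi_0=\Psi_0b+\tfrac12\mathcal S(\Psi_0^\dagger)^{-1}=\Psi_0\big(b+\tfrac12k\big),\qquad k=\Psi_0^{-1}\mathcal S(\Psi_0^\dagger)^{-1}.
\end{equation}
The form $k$ is Hermitian and $|k|\le C\ep V^{-3/4}$. The curvature of $b+\frac12k$ is $\Psi_0^{-1}\Theta_0\Psi_0$. Taking skew-Hermitian parts, we obtain
\begin{equation}\label{B}
B:=db+b\wedge b=(\Psi_0^{-1}\Theta_0\Psi_0)^{\rm skew}-\tfrac14k\wedge k,\qquad |B|\le C\ep V^{-3/2}.
\end{equation}
Since $b(Y)=0$, we have $\mathcal L_Yb=B(Y,\cdot)$. By \eqref{Y}, this is
\begin{equation}\label{transport}
\na_Yb+b=B(Y,\cdot)-b\circ W .
\end{equation}
Put $w=V|b|/(2-V^{-1/2})$. Where $w>0$, equations \eqref{Y}, \eqref{B} and \eqref{transport} give
\[ Y(w)\le-\Big(1-|Y|^2+\tfrac14|Y|^2V^{-1/2}-|W|\Big)w+C\ep V^{-1/2}\le V^{-1/2}\Big(C\ep-\frac w8\Big). \]
The compact set $\{V\le t\}$ is invariant under the backward flow, so $Y(w)\ge0$ at a positive maximum of $w$ on this set. Hence $|b|\le C\ep V^{-1}$. By \eqref{b}, $|\hn\Psi_0|\le C\ep V^{-1/2}$.

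It follows that $|(\na\Psi_0)\Psi_0^{-1}|\le C$, and thus $|\na\Psi_0|+|\na(\Psi_0^{-1})|\le CV^{1/2}$. Differentiating \eqref{B}, we find $|\na B|\le C\ep V^{-3/2}$. Next we differentiate \eqref{transport}. Using \eqref{Y}, the boundedness of the curvature, and $|b|+|\na_Yb|\le C\ep V^{-1}$, we get
\[ |\na_Y\na b+2\na b|\le C\ep|\na b|+C\ep V^{-1}. \]
So $w=V|\na b|$ satisfies $Y(w)\le C\ep-w/2$ where it is positive, and the same argument gives $|\na b|\le C\ep V^{-1}$. The remaining estimate follows by differentiating the middle expression in \eqref{b}.
\end{proof}

Let $P_0$ be the bundle of spin frames of $M_0$, and regard $e_0,\omega_0,\theta_0$ as forms on $P_0$. For $p\in P_0$, let $\Psi_0(p)$ and $\hn_a\Psi_0(p)$ be the matrices of components in the frame $p$.

\begin{lem}\label{chart}
The map
\[ \iota:(P_0\times\mathbb C^*)/\{\pm1\}\to GL_2(\mathbb C),\qquad \iota(p,\lambda)=\lambda\Psi_0(p), \]
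is a diffeomorphism. Define $F_a(\lambda\Psi_0(p))=\lambda\hn_a\Psi_0(p)$, and set $F_a=0$ on singular matrices. Then, for all $2\times 2$ matrices $\Psi$ and $\Psi'$,
\begin{equation}\label{Lipschitz}
|F(\Psi)|\le C\ep\,s(\Psi),\qquad|F(\Psi)-F(\Psi')|\le C\ep|\Psi-\Psi'| .
\end{equation}
\end{lem}
\begin{proof}
First regard $\Psi=\lambda\Psi_0(p)$ and $F_a=\lambda\hn_a\Psi_0(p)$ as functions on the domain of $\iota$. We have $s(\Psi)\simeq|\lambda|V^{-1/2}$, so \eqref{almost} gives $|F|\le C\ep\,s(\Psi)$. With $\ell=d\lambda/\lambda$,
\begin{equation}\label{dPsi}
d\Psi=(\ell-\theta_0)\Psi+e_0^aF_a .
\end{equation}
The form $\ell-\theta_0=\ell+\frac i2\sigma(\omega_0)+\frac12\sigma(e_0)$ is a coframe with values in $\mathfrak{gl}_2(\mathbb C)$, and $|\ell-\theta_0|^2$ is a complete metric. Since $|F\Psi^{-1}|\le C\ep$, equation \eqref{dPsi} shows that
\begin{equation}\label{bilip}
|d\Psi\,\Psi^{-1}|\simeq|\ell-\theta_0| .
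\end{equation}
Thus $\iota$ pulls the right-invariant metric of $GL_2(\mathbb C)$ back to a complete metric, and is a covering map. The fiber over $o$ is a deformation retract of the domain. It is mapped diffeomorphically onto $\mathbb C^*\cdot SU(2)$, which is a deformation retract of $GL_2(\mathbb C)$. Hence the covering has one sheet.

By \eqref{almost} and \eqref{bilip},
\[ |dF|\le C\ep|\lambda|V^{-1/2}|\ell-\theta_0|\le C\ep\,s(\Psi)\,|\Psi^{-1}|\,|d\Psi|\le C\ep|d\Psi| \]
on $GL_2(\mathbb C)$. The extension of $F$ by zero is continuous, and the singular matrices have real codimension two. This proves \eqref{Lipschitz}.
\end{proof}

\subsection{The formula}
Let $(M,g)$ be any oriented Riemannian $3$-manifold with a spin structure, and let $\Psi$ be a section of $\mathrm{Hom}(\mathbb C^2,\mathbb S)$ over $M$. The map $F$ is $SU(2)$-equivariant. Hence the formula
\[ \xi_a(\Psi)=\hn_a\Psi-F_a(\Psi), \]
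written in a local spin frame, defines a global one-form $\xi$ with values in $\mathrm{Hom}(\mathbb C^2,\mathbb S)$. It vanishes when $M=M_0$ and $\Psi=\Psi_0$.

Suppose now that $\Psi$ is smooth and invertible. In a local spin frame, Lemma \ref{chart} gives $\Psi=\lambda\Psi_0(p)$, where $p$ and $\lambda$ are local maps into $P_0$ and $\mathbb C^*$. The projection of $p$ is a map $\Phi:M\to M_0$ that does not depend on the frame. We pull back $e_0,\omega_0,\theta_0,V,W_{ab}$ and $\ell$ by $(p,\lambda)$ and keep their names. Set
\begin{gather*}
\alpha=e_0-e,\qquad\beta=\omega_0-\omega,\qquad\cC=\theta-\theta_0+\ell=\tfrac12\sigma(\alpha)+\tfrac i2\sigma(\beta)+\ell,\\
\eta=\cC\Psi,\qquad\cT=\Psi\Psi^\dagger=|\lambda|^2\cT_0=N+\sigma(J).
\end{gather*}
These quantities are tensorial, and $N=|\lambda|^2V=\frac12|\Psi|^2$. Define the two-form
\begin{equation}\label{Xi}
\Xi=-\Ima\tr(\fe\wedge\cC\,\cT)=-N\,e^a\wedge\beta^a-\epsilon_{abc}J^a\,e^b\wedge\alpha^c-2J^ae^a\wedge\Ima\ell .
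\end{equation}

\begin{prop}\label{formula}
If $R$ is the scalar curvature of $g$, then
\begin{equation}\label{identity}
d\Xi=\Big(\frac N2(R+6)+|\eta|^2-|\sigma_a\eta_a|^2\Big)dv_g+N\mathcal R,
\end{equation}
where
\[ \mathcal R=\tfrac12W_{ab}\epsilon_{bcd}\,e^a\wedge\alpha^c\wedge\alpha^d-\epsilon_{abc}W_{cd}\,e^a\wedge\alpha^b\wedge\alpha^d-2W_{ad}\,e^a\wedge\Ima\ell\wedge\alpha^d . \]
\end{prop}
\begin{proof}
Since $\ell$ is a closed scalar form, the connection form $\theta-\cC=\theta_0-\ell$ has curvature $\Theta_0$. Together with \eqref{dT}, this gives
\begin{align*}
d\cC+\theta\wedge\cC+\cC\wedge\theta&=\Theta-\Theta_0+\cC\wedge\cC,\\
d\cT+\theta\cT+\cT\theta^\dagger&=\cC\cT+\cT\cC^\dagger+N\sigma_cW_{cd}\,e_0^d .
\end{align*}
We differentiate $\tr(\fe\wedge\cC\,\cT)$ using these two equations and \eqref{torsion}. The terms containing $\theta$ or $\theta^\dagger$ cancel, and so do the two terms containing $\cC\wedge\cC$. What remains is
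\begin{equation}\label{four}
\begin{split}
d\Xi={}&\underbrace{\Ima\tr(\fe\wedge\Theta\cT)}_{\mathrm I}\ \underbrace{-\Ima\tr(\fe\wedge\cC\wedge\cT\cC^\dagger)}_{\mathrm{II}}\\
&\underbrace{-\Ima\tr(\fe\wedge\Theta_0\cT)-N\Ima\tr(\fe\wedge\cC\wedge\sigma_cW_{cd}\,e_0^d)}_{\mathrm{III}} .
\end{split}
\end{equation}
We have $\mathrm{Re}\tr(\sigma_a\sigma_b\cT)=2N\delta_{ab}$. By \eqref{curvature},
\[ \mathrm I=-N(\tr G-3)\,dv_g=\tfrac N2(R+6)\,dv_g . \]
The relation $\sigma_c\sigma_b=\delta_{bc}-i\epsilon_{abc}\sigma_a$ gives
\[ \mathrm{II}=-\Ima\big(\epsilon_{abc}\tr(\eta_c^\dagger\sigma_a\eta_b)\big)dv_g=\big(|\eta|^2-|\sigma_a\eta_a|^2\big)dv_g . \]
Finally, by \eqref{curvature} and $\tr(\sigma_a\sigma_b\sigma_c)=2i\epsilon_{abc}$,
\[ \mathrm{III}=N\Big(\tfrac12W_{ab}\epsilon_{bcd}\,e^a\wedge e_0^c\wedge e_0^d-\epsilon_{abc}W_{cd}\,e^a\wedge\alpha^b\wedge e_0^d-2W_{ad}\,e^a\wedge\Ima\ell\wedge e_0^d\Big). \]
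Substitute $e_0=e+\alpha$ and write $\alpha^a=\alpha_{ab}e^b$. The terms without $\alpha$ vanish because $W$ is trace-free and symmetric. The parts of the first two terms that are linear in $\alpha$ are $-W_{ab}\alpha_{ab}\,dv_g$ and $W_{ab}\alpha_{ab}\,dv_g$, and they cancel. The rest is $\mathcal R$.
\end{proof}

The static equation has removed every term that is linear in $\cC$. The remainder can therefore be absorbed pointwise, however far $g$ is from $g_0$.

\begin{cor}\label{pointwise}
Where $\Psi$ is invertible, we have $|\xi|\simeq|\eta|$, $|\Xi|\le C|\Psi||\xi|$, and
\[ d\Xi=\big(\tfrac14(R+6)|\Psi|^2+Q\big)dv_g,\qquad |Q|\le C|\xi|^2,\qquad Q\ge\tfrac12|\xi|^2-|\sigma_a\xi_a|^2 . \]
\end{cor}
\begin{proof}
By \eqref{dPsi}, $\xi=\eta+\alpha^aF_a(\Psi)$. Also $|\alpha|+|\ell|\le C|\cC|\le C|\eta|/s(\Psi)$. So \eqref{Lipschitz} gives $|\xi-\eta|\le C\ep|\eta|$. Since $N\simeq V^2s(\Psi)^2$, we have
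\[ N|\mathcal R|\le CV^2|W|\,|\eta|^2\le C\ep|\eta|^2 . \]
The assertions follow from \eqref{identity} and $\cC\,\cT=\eta\Psi^\dagger$.
\end{proof}

\section{Positivity of the total energy}
In this section $(M,g)$ is asymptotic to $\mathfrak S$ and satisfies the energy condition. Until Theorem \ref{main} we also assume that $M$ has no boundary and is oriented compatibly with $M_0$. We denote the corner by $\Sigma$.

On the distinguished end, the symmetric map $A=(g_0^{-1}g)^{-1/2}$ takes $g_0$-orthonormal frames to $g$-orthonormal frames. The end is simply connected, so $A$ lifts to spin frames. We use this lift to transplant $\Psi_0$ to $M$, and multiply by a cutoff function that equals $1$ for large $V$ and vanishes off the end. Call the result $\Psi_\infty$.

\begin{lem}\label{flux}
We have $\xi(\Psi_\infty)\in L^2$. For large $V$, the form $\Xi$ of $\Psi_\infty$ satisfies
\begin{equation}\label{XiU}
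\Xi=\tfrac12*\mathbb U+O\big(V|h|(|h|+|\na h|)\big).
\end{equation}
The limit \eqref{energy} exists in $(-\infty,\infty]$, and $\int_{S_t}\Xi\to8\pi\cE$.
\end{lem}
\begin{proof}
For large $V$ we have $\Phi=\mathrm{id}$, $\lambda=1$ and $\alpha=A-I=-\frac12h+O(|h|^2)$. Both connections are torsion-free, so $d\alpha+\omega_0\times\alpha=-\beta\times e$. Write $\beta^a=\beta_{ab}e^b$. Up to errors $O(|h||\na h|)$, this equation says
\[ \epsilon_{kij}\na_i\alpha_{aj}=\beta_{ka}-\delta_{ka}\tr\beta,\qquad\text{and hence}\qquad\epsilon_{mka}\beta_{ka}=(\dv\alpha-d\tr\alpha)_m . \]
The last expression is the Hodge dual of $e^a\wedge\beta^a$. The dual of $\epsilon_{abc}J^ae^b\wedge\alpha^c$ is $(\tr\alpha)J-\alpha J$. Inserting these in \eqref{Xi} gives \eqref{XiU}.

We also see that $|\cC|=O(V^{-q})$, so $|\xi|^2=O(V^{1-2q})$. This is integrable by Lemma \ref{geometry}. The integral over $S_t$ of the error in \eqref{XiU} is $O(t^{3-2q})$, which tends to zero. By Corollary \ref{pointwise}, $d\Xi$ is the sum of a nonnegative form and an integrable form, so the limit exists.
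\end{proof}

\begin{prop}\label{integral}
Let $\Psi=\Psi_\infty+\phi$, where $\phi$ is smooth with compact support, and let $\xi=\xi(\Psi)$. Then
\begin{equation}\label{coercive}
8\pi\cE\ge\int_M\Big(\tfrac12|\xi|^2-|\sigma_a\xi_a|^2\Big)dv_g .
\end{equation}
\end{prop}
\begin{proof}
Take $t$ large. Choose a compact smooth domain $K$ that contains $\Sigma$ and $\operatorname{supp}\phi$ in its interior, and whose boundary consists of $S_t$ and possibly of other components near which $\Psi=0$. We may assume that $\Psi=0$ outside $K\cup\{V\ge t\}$.

The matrices of rank one form a submanifold of real codimension two, and the zero matrix has codimension eight. By transversality, $\Psi$ is the limit in $C^\infty(K)$ of sections $\Psi_j$ that are invertible outside a compact curve transverse to $\Sigma$ and $\pl K$. Let $\xi_j$ and $\Xi_j$ be the corresponding forms. By Corollary \ref{pointwise}, $\Xi_j$ and $d\Xi_j$ are bounded off the curve. Removing thin tubes around the curve, we see that Stokes' theorem holds for $\Xi_j$ on $K$ cut along $\Sigma$.

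Along $\Sigma$, choose a frame with $e_3=\nu$. The pullbacks to $\Sigma$ of $e,e_0,\omega_0,\ell,N,J$ are the same from both sides, and the pullback of $e^a\wedge\omega^a$ is $-H\,d\Sigma$. By \eqref{Xi}, the value of $\Xi_j$ on the $+$ side exceeds that on the $-$ side by $N(H_--H_+)\,d\Sigma\ge0$. Therefore
\[ \int_{\pl K}\Xi_j\ge\int_Kd\Xi_j\ge\int_K\Big(\tfrac12|\xi_j|^2-|\sigma_a(\xi_j)_a|^2\Big)dv_g . \]
Let $j\to\infty$. By \eqref{Lipschitz}, $\xi_j\to\xi$ uniformly. On $S_t$ the section $\Psi$ is invertible, so $\Xi_j\to\Xi$. On the rest of $\pl K$, $|\Xi_j|\le C|\Psi_j||\xi_j|\to0$. Now let $t\to\infty$ and use Lemma \ref{flux}.
\end{proof}

\begin{theorem}\label{main}
There is a universal constant $\ep_0>0$ with the following property. Let $\mathfrak S$ be an $\ep_0$-nearly anti-de Sitter spacetime. If $(M,g)$ is asymptotic to $\mathfrak S$ and satisfies the energy condition, then
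\[ \cE\ge0 . \]
If $\cE=0$, then there is an isometry $\Phi:(M,g)\to(M_0,g_0)$. If in addition $g=g_0$ on the distinguished end, then $\Phi$ is the identity there.
\end{theorem}
\begin{proof}
Assume first that $M$ is oriented and has no boundary. We solve the nonlinear Dirac equation $\sigma_a\xi_a(\Psi)=0$.

Let $\hD=\sigma_a\hn_a=\sigma_a\na_a-\frac32$. The operator $\sigma_a\na_a$ is formally skew-adjoint. This fact and the Lichnerowicz formula give, for smooth compactly supported $\phi$,
\begin{align}
\label{L2}\|\hD\phi\|^2&=\|\sigma_a\na_a\phi\|^2+\tfrac94\|\phi\|^2,\\
\label{Lich}\|\hD\phi\|^2&=\|\hn\phi\|^2+\tfrac14\int_M(R+6)|\phi|^2+\tfrac12\int_\Sigma(H_--H_+)|\phi|^2\ge\|\hn\phi\|^2,
\end{align}
where $\|\cdot\|$ is the $L^2$ norm. By \eqref{L2}, the closure of $\hD$ is injective with closed range. Suppose $\psi\in L^2$ is orthogonal to the range. Then $\sigma_a\na_a\psi=-\frac32\psi$, and $\psi\in H^1_{loc}$ because the metric is locally Lipschitz. Pairing with $\chi^2\psi$ for a cutoff function $\chi$ gives $\frac32\|\chi\psi\|\le\sup|\na\chi|\,\|\psi\|$. By completeness, $\psi=0$. Hence $\hD$ has an inverse on $L^2$ of norm at most $\frac23$. This bound does not depend on $(M,g)$.

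For $\Psi=\Psi_\infty+\phi$, the equation $\sigma_a\xi_a(\Psi)=0$ reads
\[ \phi=\hD^{-1}\sigma_a\big(F_a(\Psi_\infty+\phi)-F_a(\Psi_\infty)-\xi_a(\Psi_\infty)\big). \]
By Lemma \ref{flux} and \eqref{Lipschitz}, the right-hand side is a contraction of $L^2$ when $\ep_0$ is small. Let $\phi$ be its fixed point. There are smooth compactly supported $\phi_j$ with $\phi_j\to\phi$ and $\hD\phi_j\to\hD\phi$ in $L^2$. By \eqref{Lich} and \eqref{Lipschitz}, $\xi(\Psi_\infty+\phi_j)\to\xi(\Psi)$ in $L^2$. Passing to the limit in \eqref{coercive}, we obtain
\begin{equation}\label{positive}
16\pi\cE\ge\int_M|\xi(\Psi)|^2\,dv_g\ge0 .
\end{equation}

Suppose $\cE=0$. Then $\hn\Psi=F(\Psi)$, so $|\na\Psi|\le C|\Psi|$ and $\Psi$ is locally Lipschitz. Since $\tr\theta=0$,
\[ |d\det\Psi|\le C|\Psi||F(\Psi)|\le C|\Psi|\,s(\Psi)\le C|\det\Psi| . \]
Thus $\det\Psi$ vanishes either everywhere or nowhere. In the first case $|\phi|\ge s(\Psi_\infty)\simeq V^{-1/2}$ for large $V$, which contradicts $\phi\in L^2$ by Lemma \ref{geometry}. So $\Psi$ is invertible, and $\Phi$ is defined on all of $M$. The equation shows that $\Psi$ is smooth up to $\Sigma$ from each side. By Corollary \ref{pointwise}, $\cC=0$, and in particular $e_0=e$. Hence $\Phi$ is a $C^1$ local isometry. Since $M$ is complete and $M_0$ is simply connected, $\Phi$ is an isometry.

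Suppose also that $g=g_0$ on the end. For large $V$ we then have $\xi(\Psi_\infty)=0$, so $\big|d|\phi|\big|\le(\frac12+C\ep)|\phi|$. If $\phi$ is not identically zero in this region, it is nowhere zero there. Integrating along $Y$ and using $|Y|\to1$, we get $|\phi|\ge cV^{-3/4}$ for some $c>0$. This again contradicts $\phi\in L^2$. Hence $\Phi$ is the identity for large $V$, and therefore on the whole end.

It remains to remove the initial assumption. If $\pl M\neq\emptyset$, double $M$ across its boundary. The new corner satisfies $H_--H_+=2H\ge0$. If the resulting manifold is not orientable, pass to its orientation cover. The distinguished end is simply connected, so either operation produces a connected manifold with at least two copies of it. By the case already proved, $\cE\ge0$. Equality is impossible, because $M_0$ has only one end.
\end{proof}

\begin{remark}
The energy controls the deviation of $g$ from the reference. Indeed $\alpha=d\Phi-I$ in the frames determined by $\Psi$, and $s(\Psi)^2\simeq|\det\Psi|/(V\circ\Phi)$. For oriented $M$ without boundary, \eqref{positive} thus gives, with a universal constant,
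\[ \int_{\{\det\Psi\ne0\}}\frac{|\det\Psi|}{V\circ\Phi}\,\operatorname{dist}^2\big(d\Phi,SO(3)\big)\,dv_g\le C\,\cE . \]
\end{remark}

\begin{cor}\label{rigid}
Let $\Omega_0\subset M_0$ be a compact smooth domain with connected complement. Let $(\Omega,g)$ be compact and connected with $R\ge-6$. Suppose there is an isometry $\pl\Omega\to\pl\Omega_0$ under which the outward mean curvatures satisfy $H\ge H_0$. Then it extends to an isometry $\Omega\to\Omega_0$.
\end{cor}
\begin{proof}
Glue $\Omega$ to $M_0\setminus\Omega_0$. The result satisfies the energy condition and has $\cE=0$. The isometry $\Phi$ of Theorem \ref{main} is the identity on the end, and hence on the connected set $M_0\setminus\Omega_0$.
\end{proof}

\section{Positivity of the quasi-local energy}
In this section we apply Theorem \ref{main} to the energy \eqref{qle}. We use the quasi-spherical extension of Bartnik \cite{Bartnik} and Shi--Tam \cite{ST02}, whose hyperbolic version is in \cite{WY07,ST07}. The monotonicity formula \eqref{monotone} is due to Lu--Miao \cite{LM}, and we include its short proof.

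\begin{theorem}\label{quasilocal}
Let $\mathfrak S$ be as in Theorem \ref{main}. Let $(\Omega,g,k)$ be a compact connected initial data set with $\tr k=0$ and $R+6\ge|k|^2$. Suppose $\pl\Omega$ consists of a surface $\Sigma$ with outward mean curvature $H>|\tr_\Sigma k|$ and a possibly empty union of minimal surfaces. Let $X$ be an isometric embedding of $\Sigma$ onto the boundary of a compact convex domain $\Omega_0\subset M_0$, with positive definite second fundamental form and $\nu(V)\ge0$. Then
\[ E\Big(\Sigma,X,\frac\pl{\pl t}\Big)\ge\frac1{8\pi}\int_\Sigma V(H_0-H)\,d\Sigma\ge0 . \]
The energy vanishes if and only if $k=0$ and $X$ extends to an isometry from $\Omega$ onto $\Omega_0$.
\end{theorem}
\begin{proof}
The first inequality holds because $|\vec H|^2=H^2-(\tr_\Sigma k)^2$.

The manifold $M_0$ is simply connected and negatively curved. So the exterior of $\Omega_0$ is foliated by the surfaces $\Sigma_r$ at distance $r$ from $\Omega_0$, and $g_0=dr^2+\gamma_r$ there. Let $A$ be the shape operator of $\Sigma_r$, let $H_0=\tr A$, and let $K$ be the Gauss curvature. The Riccati equation is $\na_rA+A^2=I+O(|W|)$. It shows that $A>0$ and that $A\to I$ uniformly as $r\to\infty$. Its tangential derivative then shows that $\na A$ is bounded. Hence
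\[ H_0\to2,\qquad K+3=\det A+2-W(\nu,\nu)>0,\qquad K\to0 . \]
Since $\na^2V>0$, we have $\nu(V)\ge0$ on every $\Sigma_r$. Since $|Y|<1$, we have $V=O(e^r)$.

For a positive function $u$, the surface $\Sigma_r$ has mean curvature $H_0/u$ in the metric $g_u=u^2dr^2+\gamma_r$. By the Gauss and Riccati equations, $g_u$ has scalar curvature $-6$ if and only if
\begin{equation}\label{evolve}
\pl_r\Big(\frac{H_0}u\,d\Sigma_r\Big)=\Big(-\Delta_ru+(K+3)u+\frac{\det A}u\Big)d\Sigma_r .
\end{equation}
This holds for $u=1$, and so it is equivalent to the parabolic equation
\begin{equation}\label{parabolic}
H_0\,\pl_ru=u^2\Delta_ru+(K+3)(u-u^3).
\end{equation}
We solve \eqref{parabolic} with $u=H_0/H$ at $r=0$. Let $c(r)=\min_{\Sigma_r}(K+3)/H_0$, which is positive and tends to $\frac32$. Solutions of $y'=c(r)(y-y^3)$ are upper barriers when $y\ge1$ and lower barriers when $0<y\le1$. They satisfy $(y^{-2}-1)'=-2c(r)(y^{-2}-1)$. Hence $u$ stays between two positive constants, exists for all $r$, and satisfies $u-1=O(e^{-2r})$. On parabolic cylinders of unit size, $\gamma_r$, $H_0$ and $K$ are uniformly Lipschitz. The Krylov--Safonov and Schauder estimates, applied to $u-1$, give $|\na u|+|\pl_ru|=O(e^{-2r})$.

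Glue $(\Omega,g)$ to the exterior with the metric $g_u$. The mean curvatures agree along $\Sigma$, so the result satisfies the energy condition. It is asymptotic to $\mathfrak S$ with $q=2$ and $h=(u^2-1)dr^2$. On the exterior $R=-6$, so the form $d\Xi$ of $\Psi_\infty$ is integrable near infinity, and its flux may be computed on the surfaces $\Sigma_r$. We have $\mathbb U(\pl_r)=VH_0(u^2-1)$ and $|\Sigma_r|=e^{(2+o(1))r}$. By \eqref{XiU},
\begin{equation}\label{limit}
8\pi\cE=\lim_{r\to\infty}\frac12\int_{\Sigma_r}VH_0(u^2-1)=\lim_{r\to\infty}m(r),\qquad m(r)=\int_{\Sigma_r}VH_0\Big(1-\frac1u\Big).
\end{equation}

The static equation and the Gauss equation give
\[ \Delta_rV=3V-\na^2V(\nu,\nu)-H_0\,\nu(V)=V(K+3-\det A)-H_0\,\nu(V). \]
Using this and \eqref{evolve}, and integrating by parts, we obtain
\begin{equation}\label{monotone}
\begin{split}
m'(r)&=\int_{\Sigma_r}\Big[\big(H_0\,\nu(V)+V\det A\big)\Big(1-\frac1u\Big)+(u-1)\big(\Delta_rV-(K+3)V\big)\Big]\\
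&=-\int_{\Sigma_r}\big(H_0\,\nu(V)+V\det A\big)\frac{(u-1)^2}u\le0 .
\end{split}
\end{equation}
By \eqref{limit} and Theorem \ref{main}, $\int_\Sigma V(H_0-H)=m(0)\ge8\pi\cE\ge0$.

If the quasi-local energy vanishes, then $m(0)=\cE=0$, and \eqref{monotone} forces $u\equiv1$. The isometry $\Phi$ of Theorem \ref{main} is then the identity on the exterior, so it maps $\Omega$ onto $\Omega_0$ and extends $X$. In particular $R=-6$, and $k=0$. The converse is immediate.
\end{proof}

The convexity hypotheses hold for every level set $S_t$ with $t>1$, and for its small perturbations, so they put no bound on the size of $\Sigma$. Taking $\Omega$ inside the reference gives a global counterpart, within the static slice, of the minimizing property in \cite[\S 4]{CWWY}. No infinitesimal rigidity is needed.

\begin{cor}
Let $\Sigma$ be a closed connected surface in $M_0$ with positive outward mean curvature. Then $E(\Sigma,X,\pl/\pl t)\ge0$ for every isometric embedding $X$ as in Theorem \ref{quasilocal}. Equality holds if and only if $X$ extends to an isometry between the enclosed regions.
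\end{cor}

\begin{thebibliography}{99}
\bibitem{AH} Z. An and L.-H. Huang, \emph{Strict stability of the ADM mass and static vacuum extensions}, arXiv:2609.28101.
\bibitem{ACD} M. T. Anderson, P. T. Chru\'sciel and E. Delay, \emph{Non-trivial, static, geodesically complete, vacuum space-times with a negative cosmological constant}, J. High Energy Phys. 10 (2002), 063.
\bibitem{AD} L. Andersson and M. Dahl, \emph{Scalar curvature rigidity for asymptotically locally hyperbolic manifolds}, Ann. Global Anal. Geom. 16 (1998), 1--27.
\bibitem{Bartnik} R. Bartnik, \emph{Quasi-spherical metrics and prescribed scalar curvature}, J. Differential Geom. 37 (1993), 31--71.
\bibitem{BH} S. Brendle and P.-K. Hung, \emph{Systolic inequalities and the Horowitz--Myers conjecture}, arXiv:2406.04283.
\bibitem{CWWY} P.-N. Chen, M.-T. Wang, Y.-K. Wang and S.-T. Yau, \emph{Quasi-local energy with respect to a static spacetime}, Adv. Theor. Math. Phys. 22 (2018), 1--23.
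\bibitem{CS} M. C. N. Cheng and K. Skenderis, \emph{Positivity of energy for asymptotically locally AdS spacetimes}, J. High Energy Phys. 08 (2005), 107.
\bibitem{CDLS} P. T. Chru\'sciel, E. Delay, J. M. Lee and D. N. Skinner, \emph{Boundary regularity of conformally compact Einstein metrics}, J. Differential Geom. 69 (2005), 111--136.
\bibitem{CH} P. T. Chru\'sciel and M. Herzlich, \emph{The mass of asymptotically hyperbolic Riemannian manifolds}, Pacific J. Math. 212 (2003), 231--264.
\bibitem{CW} P. T. Chru\'sciel and R. Wutte, \emph{Positivity of holographic energy}, arXiv:2604.08183.
\bibitem{GL} C. R. Graham and J. M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. 87 (1991), 186--225.
\bibitem{HW} A. Hickling and T. Wiseman, \emph{Vacuum energy is non-positive for $(2+1)$-dimensional holographic CFTs}, Classical Quantum Gravity 33 (2016), 045009.
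\bibitem{Lee} J. M. Lee, \emph{Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. 183 (2006), no. 864.
\bibitem{LM} S. Lu and P. Miao, \emph{Minimal hypersurfaces and boundary behavior of compact manifolds with nonnegative scalar curvature}, J. Differential Geom. 113 (2019), 519--566.
\bibitem{Nester} J. M. Nester, \emph{A new gravitational energy expression with a simple positivity proof}, Phys. Lett. A 83 (1981), 241--242.
\bibitem{QY} J. Qing and W. Yuan, \emph{On scalar curvature rigidity of vacuum static spaces}, Math. Ann. 365 (2016), 1257--1277.
\bibitem{SY} R. Schoen and S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. 65 (1979), 45--76.
\bibitem{ST02} Y. Shi and L.-F. Tam, \emph{Positive mass theorem and the boundary behaviors of compact manifolds with nonnegative scalar curvature}, J. Differential Geom. 62 (2002), 79--125.
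\bibitem{ST07} Y. Shi and L.-F. Tam, \emph{Rigidity of compact manifolds and positivity of quasi-local mass}, Classical Quantum Gravity 24 (2007), 2357--2366.
\bibitem{WY07} M.-T. Wang and S.-T. Yau, \emph{A generalization of Liu--Yau's quasi-local mass}, Comm. Anal. Geom. 15 (2007), 249--282.
\bibitem{WY09} M.-T. Wang and S.-T. Yau, \emph{Isometric embeddings into the Minkowski space and new quasi-local mass}, Comm. Math. Phys. 288 (2009), 919--942.
\bibitem{Wang} X. Wang, \emph{The mass of asymptotically hyperbolic manifolds}, J. Differential Geom. 57 (2001), 273--299.
\bibitem{Witten} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. 80 (1981), 381--402.
\bibitem{ZZ} Y. Zhang and B. Zhao, \emph{Scalar curvature rigidity of small spherical caps with arbitrary fill-ins}, arXiv:2610.18413.
\end{thebibliography}
\end{document}
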